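# The hitting time for simple spectrum in the random graph process

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, with high probability, every graph in the Erdős–Rényi process has simple adjacency spectrum unless it has two isolated vertices or three universal vertices. This settles, in hitting-time form, the conjecture of Luh and Vu that the threshold for simple spectrum has order $\log n/n$. The best previous result required $p\ge \log^{7+\varepsilon}n/n$. We also find the sharp threshold for all eigenvectors to have no zero coordinate.

## 1. Introduction

A graph has *simple spectrum* if its adjacency matrix has no repeated eigenvalue. Isomorphism of such graphs can be tested in polynomial time [2], and Babai conjectured that $G(n,1/2)$ has simple spectrum with probability $1-o(1)$ (whp).

**Previous results.**

- Tao and Vu [15] proved Babai's conjecture. Nguyen, Tao and Vu [13] bounded the eigenvalue gaps. They also showed, for constant $p$, that whp no eigenvector of $G(n,p)$ has a zero coordinate, answering a question of Dekel, Lee and Linial [6].
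- Luh and Vu [11] proved simplicity for $\min(p,1-p)\ge n^{-1+\varepsilon}$. In their Section 2 they conjectured that the true threshold has order $\log n/n$.
- The best range I know of, both for simplicity and for nonvanishing of eigenvectors, is $\min(p,1-p)\ge C\log^{7+\varepsilon}n/n$, due to Lopatto and Luh [10].

At the scale $\log n/n$, the multiplicity of the single eigenvalue $0$ is understood through the work of Costello and Vu [5], Addario-Berry and Eslava [1], and Basak and Rudelson [3]. For sparse matrices with generic nonzero entries, where simplicity depends only on the pattern of zeros, see Shimura [14].

**New results.** Let $N=\binom n2$, and let $G_0\subset\dots\subset G_N$ be the random graph process on $[n]$. A vertex is *universal* if it has degree $n-1$.

**Theorem 1.** *Whp, simultaneously for all $0\le m\le N$, the graph $G_m$ has simple spectrum if and only if it has at most one isolated vertex and at most two universal vertices.*

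*Moreover, for fixed $\varepsilon>0$, whp the following holds simultaneously for all $(\frac14+\varepsilon)n\log n\le m\le N/2$. Every nonzero eigenvalue of $G_m$ is simple, and the multiplicity of $0$ is the number of isolated vertices.*

So the spectrum becomes simple exactly when the second-to-last isolated vertex disappears. It stays simple until the third universal vertex appears. Since $G(n,p)$ is distributed as $G_m$ at an independent binomial time, the Poisson limit for the number of isolated vertices gives the critical windows.

**Corollary 2.** *Fix $x\in\mathbb R$ and put $\mu=e^{-x}$. The probability that $G(n,p)$ has simple spectrum tends to $(1+\mu)e^{-\mu}$ if $np=\log n+x$, and to $(1+\mu+\mu^2/2)e^{-\mu}$ if $n(1-p)=\log n+x$.*

**Theorem 3.** *Fix $\varepsilon>0$. If $\min(p,1-p)\ge(1+\varepsilon)\log n/n$, then whp no eigenvector of $G(n,p)$ has a zero coordinate.*

The constant $1$ is sharp, because one isolated vertex or two universal vertices produce an eigenvector with zeros. Unlike [10], we give no lower bounds on the size of gaps or coordinates.

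Both theorems rest on a structure theorem. For $v\in\mathbb R^n$ and nonempty $Z\subseteq[n]$, let $\rho_k(v;Z)$ be the probability that
$$v_{i_1}+\dots+v_{i_k}=v_{i_{k+1}}+\dots+v_{i_{2k}}\tag{1}$$
for independent uniform indices in $Z$. Put $\sigma=(\log\log\log n)/p$. A vector is *sparse* if it has at most $\sigma$ nonzero entries, and *spread* otherwise.

**Theorem 4.** *Fix $c,\gamma,C>0$, and let $c\log n/n\le p\le1/2$. Let $M=A+F$, where $A$ is the adjacency matrix of $G(n,p)$ and $F$ is any deterministic real symmetric matrix. Let $y\in\mathbb R^n$ be deterministic. With probability $1-O(e^{-n})$, every spread vector $v$ that is an eigenvector of $M$ or satisfies $Mv=y$ has*
$$\rho_k(v;[n])\le n^{-C}\qquad\text{for all }k\ge\gamma\log n.$$
*The implied constant depends only on $c,\gamma,C$.*

**Method.** Addario-Berry and Eslava [1] decouple a random *time* from a random matrix. They freeze the rows that determine the time, prove an estimate uniform in the frozen rows by exposing the other vertices one at a time, and then average.

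Our argument resembles theirs in freezing rows, here to decouple a random *eigenpair*. Suppose an eigenvector satisfies many relations (1) on a set $U$. We guess a system of such relations at random, as in the counting method of Ferber, Jain, Luh and Samotij [7]. After a correct guess, the rows outside $U$ and only $O(n/\log n)$ rows in $U$ determine a short list of candidates. We freeze these rows and expose the rest. A comparison in the style of Halász [8] and Kahn, Komlós and Szemerédi [9] shows that a candidate is much less likely to survive than the guess was to be correct.

## 2. Conventions

Throughout, $n$ is large, $c\log n/n\le p\le1/2$ and $G=G(n,p)$. All estimates are uniform in $p$, $F$ and $y$. Put
$$t=\lceil n/\log n\rceil,$$
so that $pt\ge c$ and $n^{O(t)}=e^{O(n)}$. We write $M_P$ for the principal submatrix on $P$. We use four standard facts.

- **Chernoff.** A binomial variable of mean $\mu$ is at most $\mu/2$ with probability at most $e^{-\mu/8}$.
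- **Littlewood–Offord** ([5]; see [1, Proposition 5.1(a)]). If $v$ has $j\ge 1$ nonzero entries and $x$ has independent Bernoulli$(p)$ entries, then $\sup_\beta\mathbb P(x\cdot v=\beta)=O((jp)^{-1/2})$.
- **Sumsets** [12]. Nonempty compact subsets of a torus satisfy $|B+B'|\ge\min(1,|B|+|B'|)$, where $|\cdot|$ is Haar probability measure.
- **Transfer.** The graph $G(n,m/N)$ has exactly $m$ edges with probability at least $1/(N+1)$. Hence any event is at most $N+1$ times as likely in $G_m$ as in $G(n,m/N)$.

## 3. Additive relations

Fix $v$ and write $\rho_k(Z)=\rho_k(v;Z)$. Identify the additive group generated by the entries of $v$ with $\mathbb Z^d$. On the torus $(\mathbb R/\mathbb Z)^d$ put
$$\varphi_Z(\alpha)=\frac1{|Z|}\sum_{j\in Z}e^{2\pi i\alpha\cdot v_j}.$$
Then $\rho_k(Z)=\int|\varphi_Z|^{2k}$. By Fourier inversion, for independent uniform indices in $Z$, any fixed signs and any $\beta$,
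$$\mathbb P(\pm v_{i_1}\pm\dots\pm v_{i_{2k}}=\beta)\le\rho_k(Z).\tag2$$
Directly from the definition,
$$\rho_k(Z)\ge n^{-k},\qquad \rho_k(Z')\le(|Z|/|Z'|)^{2k}\rho_k(Z)\quad\text{for }\emptyset\ne Z'\subseteq Z.\tag3$$

**Lemma 5.** *Let $|Z|\ge t$. Let $(x_j)_{j\in Z}$ be independent Bernoulli$(p)$ variables, and put $D=\sum x_j$ and $\Sigma=\sum x_jv_j$. Let $\beta\in\mathbb R$.*

*(a) If $1\le k\le\log n$, then $\mathbb P(\Sigma=\beta,\ D\ge2k)\le2\rho_k(Z)$.*

*(b) For fixed $\ell\ge1$ and $\eta>0$ there is a constant $k_0=k_0(\ell,\eta)$ with the following property. If $p|Z|\ge k_0$ and $v$ is nonzero on at least half of $Z$, then $\mathbb P(\Sigma=\beta,\ D\ge2k_0)\le\eta\rho_\ell(Z)$.*

*Proof.* (a) First let $p\le n^{-1/2}$. Then $\mathbb P(D>n^{2/3})\le \exp(-n^{2/3})=o(n^{-k})$. Given $D\in[2k,n^{2/3}]$, list the support of $x$ in random order and condition on all but the last $2k$ elements. Each possible final tuple has probability at most $(|Z|-D)^{-2k}=(1+o(1))|Z|^{-2k}$. Now apply (2) and (3).

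Next let $p>n^{-1/2}$. Since $|1-p+pe^{is}|\le\exp(-\frac p2(1-\cos s))$,
$$\mathbb P(\Sigma=\beta)\le\int\exp\Big(-\frac{p|Z|}2(1-|\varphi_Z|)\Big).$$
We have $e^{-2(1-s)}\le s$ on $[\frac12,1]$, and $p|Z|\ge\sqrt n/\log n$. So the integrand is at most $|\varphi_Z|^{2k}$ where $|\varphi_Z|\ge\frac12$. Elsewhere it is at most $e^{-p|Z|/4}=o(n^{-k})$.

(b) If $\rho_1(Z)>\frac12$, then $\rho_\ell(Z)\ge2^{-\ell}$ by Jensen's inequality, and the Littlewood–Offord bound suffices.

Otherwise $g=1-|\varphi_Z|^2$ has integral at least $\frac12$. The function $\sqrt g$ is subadditive, because $2g(\alpha)=\mathbb E|1-e^{2\pi i\alpha\cdot(v_{i_1}-v_{i_2})}|^2$. Let $B_s=\{\sqrt g\le s\}$. Then $|B_{1/2}|<1$, and $B_{1/2}$ contains the $j$-fold sumset of $B_{1/(2j)}$. Hence
$$|B_{1/(2j)}|\le|B_{1/2}|/j\le(4/3)^\ell\rho_\ell(Z)/j.$$
Splitting the integral at $B_{1/(2j)}$ gives, for $k_0\ge\ell$,
$$\rho_{k_0}(Z)\le\Big(\frac{(4/3)^\ell}j+\Big(1-\frac1{4j^2}\Big)^{k_0-\ell}\Big)\rho_\ell(Z).$$
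Choose $j$ and then $k_0$ large, and apply (a). ∎

Fix an integer $\ell\ge2$. Call $Z$ *poor* (for $v$) if $|Z|\ge t$ and $\rho_\ell(Z)<n^{-\ell/2}$. Call $U$ *rich* if it has no poor subset. Subsets of rich sets are rich.

Let $\rho^*(Z)$ be the probability of (1), with $k=\ell$, for a uniform tuple of *distinct* indices in $Z$. For any $2\ell\le j\le|Z|$, the number $\rho^*(Z)$ is the average of $\rho^*$ over the $j$-subsets of $Z$.

**Lemma 6.** *A disjoint union of poor sets is poor. If $|Z|\ge t$ and $Z$ is not poor, then $\rho^*(Z)=(1+o(1))\rho_\ell(Z)$.*

*Proof.* The function $\varphi$ of a disjoint union is a convex combination of those of its parts. The first claim is therefore the triangle inequality in $L^{2\ell}$.

For the second, the probability that (1) holds and two specified indices coincide is at most $\rho_{\ell-1}(Z)/|Z|$, by (2). Hölder's inequality gives
$$\rho_{\ell-1}(Z)\le\rho_\ell(Z)^{1-1/\ell}\le\sqrt n\,\rho_\ell(Z).$$
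So tuples with a repeated index contribute $o(\rho_\ell(Z))$. Finally, the indices are distinct with probability $1-o(1)$. ∎

## 4. Three typical properties

**Lemma 7.** *Fix $\delta>0$. With probability $1-O(e^{-n})$ the following hold.*

**(P1)** *For every $Z$ with $|Z|\ge3$, at most $72n/(p|Z|)$ vertices have fewer than $p|Z|/6$ neighbours in $Z$.*

**(P2)** *Every eigenvalue of every principal submatrix of $M$ has multiplicity at most $\delta n$.*

*Proof.* Fix $Y,Z$ with $|Z|\ge3$ and $p|Y||Z|>72n$. At least $|Y||Z|/3$ distinct pairs join a vertex of $Y$ to a vertex of $Z$. By Chernoff, fewer than $p|Y||Z|/6$ of them are edges with probability at most $e^{-3n}$. A union bound over $4^n$ choices proves (P1).

For (P2) we adapt the rank estimate in [1, 5]. Suppose $M_P-\lambda$ has nullity greater than $\delta n$. Being symmetric, it has an invertible principal submatrix $M_Q-\lambda$ of the same rank. Put $Y=P\setminus Q$. Then $|Y|>\delta n$ and
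$$M_Y=\lambda I+M_{Y,Q}(M_Q-\lambda)^{-1}M_{Q,Y}.$$
Also $\lambda$ is an eigenvalue of $M_{Q\cup\{\min Y\}}$. So, given the edges not contained in $Y$, there are at most $n$ choices for $\lambda$, and each determines $G[Y]$. The total probability is at most $3^nn(1-p)^{\binom{\lceil\delta n\rceil}2}=e^{-\Omega(n\log n)}$. ∎

Call $v$ a *solution*, with *data* $(\lambda,z)$, if $v\neq0$ and
$$(M-\lambda)v=z,\qquad\text{where either }z=0\text{ or }(\lambda,z)=(0,y).$$
"Equation $i$" means the $i$th row of this system.

**Lemma 8.** *Fix $\delta>0$. With probability $1-O(e^{-n})$, every spread solution has fewer than $\delta n$ zero entries.*

*Proof.* Assume (P2) with $\delta/2$ in place of $\delta$. Suppose a spread solution $v$ vanishes on a set $U$ with $|U|\ge\delta n$, and put $P=U^c$. The vectors supported on $P$ that satisfy the equations in $P$ form an affine space. This space contains $v$ and has dimension at most $\delta n/2$. Hence there is $T\subseteq U$, with $|T|\le\delta n/2$, such that on this space the equations in $T$ imply all the others.

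Fix $U$ and $T$. Reveal all edges except those between $U\setminus T$ and $P$. If $z=0$ then $\lambda$ is an eigenvalue of $M_P$, so there are at most $n+1$ possible data. For each, choose if possible a spread vector $w$ supported on $P$ that satisfies the equations in $P\cup T$. This choice depends only on the revealed edges.

On the event in question, one of the chosen vectors also satisfies all equations in $U\setminus T$. These equations are conditionally independent. By Littlewood–Offord, each holds with probability $O((p\sigma)^{-1/2})=o(1)$. The total probability is at most $3^n(n+1)\,o(1)^{\delta n/2}=O(e^{-n})$. ∎

## 5. Proof of Theorem 4

**Proposition 9.** *Fix $\ell\ge2$ and $0<\delta<\frac12$. With probability $1-O(e^{-n})$, no spread solution has a rich set of size at least $2\delta n$.*

*Deduction of Theorem 4.* Choose $\ell\ge2C+2$, and choose $\delta$ with $(8\delta)^\gamma\le e^{-C-1}$. Given a spread solution, let $Z$ be a maximal poor set, or $\emptyset$ if there is none. By Lemma 6 its complement is rich, so $|Z^c|<2\delta n$.

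Sample $2k$ indices from $[n]$. Fewer than $2\ell$ of them lie in $Z$ with probability at most $4^k(2\delta)^k\le n^{-C-1}$. Otherwise, condition on which indices lie in $Z$, and on all indices except the first $2\ell$ of these. By (2), relation (1) then has probability at most $n^{-\ell/2}\le n^{-C-1}$. Thus $\rho_k(v;[n])\le n^{-C}$. ∎

The rest of this section proves Proposition 9. Implied constants depend only on $c,\ell,\delta$. Put $s=\lfloor\delta n/10\rfloor$, and fix an integer $L\ge4$ with
$$cL\ge\max(24\ell,\ 1440/\delta).$$

Let $U\subseteq[n]$ have size $r\ge\delta n$. Let $\mathcal C(U,a,b)$ be the deterministic set of vectors with fewer than $\delta n/40$ zero entries for which $U$ is rich and
$$\min_{Z\subseteq U,\ |Z|=Lt}\rho^*(Z)=a,\qquad\min_{Z\subseteq U,\ |Z|=s}\rho^*(Z)=b.$$
This set is nonempty for at most $n^{4\ell}$ pairs $(a,b)$. By Lemma 6, all these pairs satisfy $n^{-\ell}\le a,b\le1$. Define
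$$q=a^sb^{r-s}.$$
The next two lemmas compare the two sides of the argument with this same quantity.

### 5.1 Guessing relations

A *scheme* on $U$ consists of an ordering $u_1,\dots,u_r$ of $U$ and, for each $j>t$, a tuple $(i_2,\dots,i_{2\ell})$ of distinct elements of $\{u_1,\dots,u_{j-1}\}$. A vector *fits* the scheme if, for every $j>t$, it satisfies (1) with $k=\ell$, $i_1=u_j$ and this tuple.

The fitting vectors form a linear space $W$. With $T=\{u_1,\dots,u_t\}$, restriction to $U^c\cup T$ is an isomorphism from $W$ onto $\mathbb R^{U^c\cup T}$. For $w\in W$, the entries on $T$ determine all entries on $U$.

**Lemma 10.** *Every $v\in\mathcal C(U,a,b)$ fits a uniformly random scheme with probability at least $e^{-O(n)}q$.*

*Proof.* Generate the scheme in the order $j=r,r-1,\dots$. Given the choices so far, the set $Z=\{u_1,\dots,u_j\}$ is known, and $(u_j,i_2,\dots,i_{2\ell})$ is a uniform tuple of distinct elements of $Z$. So the $j$th relation holds with conditional probability $\rho^*(Z)$.

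By averaging over subsets, this probability is at least $b$ for $j>s$, and at least $a$ for $Lt\le j\le s$. For $t<j<Lt$ it is at least $n^{-\ell}$. The product is at least $n^{-\ell Lt}q$. ∎

### 5.2 Exposing the unfrozen rows

**Lemma 11.** *Fix $K>0$ and let $n$ be large. Let $w\in\mathcal C(U,a,b)$, $\lambda\in\mathbb R$ and $z\in\mathbb R^n$. Let $R\supseteq U^c$ satisfy $|R\cap U|\le2t$. Conditionally on any outcome of the edges meeting $R$,*
$$\mathbb P\big(\text{(P1) holds and }(M-\lambda)w=z\big)\le e^{-Kn}q.$$

*Proof.* All quantities $\rho$ refer to $w$. Take subsets of $U$ attaining the minima $a$ and $b$, and delete $R$ from them. Call the results $Z_1$ and $Z_0$, respectively. Then $|Z_1|\ge Lt/2$ and $|Z_0|\ge s-2t$. By (3) and Lemma 6,
$$\rho_\ell(Z_1)=O(a),\qquad\rho_\ell(Z_0)=O(b),\qquad \rho^*(Z_0)=O(b).$$
Also $w$ is nonzero on at least half of $Z_0$. Fix $\eta\in(0,1)$ and take $k_0$ from Lemma 5(b). No implied constant below depends on $\eta$.

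*Step 1: ordering $Z_0$.* Given an order on $Z_0$, let $Z_0(i)$ be the set of predecessors of $i$. Call $i$ *late* if $|Z_0(i)|\ge t$. Call the order *balanced* if
$$\sum_{i\text{ late}}\rho^*(Z_0(i))\le4n\rho^*(Z_0).$$
In a uniformly random order, each initial segment of size at least $t$ has expected $\rho^*$ equal to $\rho^*(Z_0)$. So at least $3/4$ of all orders are balanced. For a balanced order and any set $X_0$ of late vertices, the inequality $x\le e^x$ gives
$$\prod_{i\in X_0}\rho^*(Z_0(i))\le e^{4n}\rho^*(Z_0)^{|X_0|}.\tag4$$

Suppose $G$ satisfies (P1). Then all but $O(t)$ vertices have at least $p|Z_0|/6$ neighbours in $Z_0$. In a random order, a vertex of $Z_0$ with $j$ neighbours in $Z_0$ has fewer than $2\ell$ earlier neighbours with probability at most $2\ell/(j+1)$. The expected number of vertices of $Z_0$ with fewer than $2\ell$ earlier neighbours is therefore at most $C_1t$, for a constant $C_1$. Call the order *useful* for $G$ if this number is at most $4C_1t$.

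For every $G$ satisfying (P1), at least half of all orders are both balanced and useful. By averaging, at the cost of a factor $2$, we may fix a balanced order and add to our event the requirement that it is useful.

*Step 2: choosing equations.* Let $X=U\setminus(R\cup Z_0\cup Z_1)$, so that $|X|\ge r-s-O(t)$. By (P1) and the choice of $L$, all but $\delta n/10$ vertices have at least $2\ell$ neighbours in $Z_1$. Also $p|Z_0|/6\ge2k_0$ for large $n$. So on our event there are disjoint sets as follows.

- A set $X_0\subseteq Z_0$ of at least $s-O(t)$ late vertices $i$, each with at least $2\ell$ neighbours in $Z_0(i)$.
- A set $X_1\subseteq X$ of exactly $s$ vertices, each with at least $2\ell$ neighbours in $Z_1$.
- A set $X_2\subseteq X$ of at least $r-2s-O(t)\ge\delta n/2$ vertices, each with at least $2k_0$ neighbours in $Z_0$.

Fix these three sets, at the cost of a factor $4^n$. The *test set* of $i$ is $Z_0(i)$, $Z_1$ or $Z_0$, according as $i$ lies in $X_0$, $X_1$ or $X_2$. The *test pairs* of $i$ join $i$ to its test set. No test pair meets $R$.

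*Step 3: exposure.* Reveal all pairs other than test pairs. Then reveal the test pairs one vertex at a time: first for $X_1\cup X_2$, and then for $X_0$ from last to first.

No vertex lies in the test set of a vertex processed after it. Thus the families of test pairs are disjoint, and when $i$ is processed its test pairs are the only unknown entries of row $i$. Equation $i$ then prescribes the value of $\sum_jA_{ij}w_j$ over the test set.

By Lemma 5, the conditional probability that both equation $i$ and the degree requirement for $i$ hold is at most
$$2\rho_\ell(Z_0(i)),\qquad2\rho_\ell(Z_1),\qquad\eta\rho_\ell(Z_0)$$
in the three cases. Multiply these bounds, and use Lemma 6 and (4). The probability in the lemma is at most
$$e^{O(n)}\eta^{\delta n/2}a^sb^{\,r-s-O(t)}\le e^{O(n)}\eta^{\delta n/2}q,$$
since $b\ge n^{-\ell}$. Choose $\eta$ small in terms of $K$. ∎

### 5.3 Freezing the eigenpair

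*Proof of Proposition 9.* Call $U$ *closed for $\lambda$* if every vector $h$ supported on $U^c$ for which $(M-\lambda)h$ vanishes on $U^c$ satisfies $(M-\lambda)h=0$.

*Step 1: passing to a closed set.* If $U$ is not closed, there are $h\in\ker(M_{U^c}-\lambda)$ and $i\in U$ with $M_{i,U^c}h\ne0$. Moving $i$ into $U^c$ borders the symmetric matrix $M_{U^c}-\lambda$ by a vector outside its column space. This raises the rank by two, and so lowers the nullity by one. Under (P2) we therefore reach a closed set after at most $\delta n$ moves.

Let $\mathcal B(U,a,b)$ be the event that (P1) holds and there is a solution $v\in\mathcal C(U,a,b)$, with data $(\lambda,z)$, such that $U$ is closed for $\lambda$. Call such a $v$ a *witness*. By Lemma 7, and Lemma 8 with $\delta/40$, it suffices to prove
$$\mathbb P(\mathcal B(U,a,b))\le e^{-2n}\tag5$$
for each of the at most $2^nn^{4\ell}$ triples with $|U|\ge\delta n$.

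*Step 2: few equations imply the rest.* Fix a scheme on $U$, with associated $W$ and $T$. Suppose $\mathcal B(U,a,b)$ occurs with a witness $v\in W$. Let $E$ be the affine space of $w\in W$ satisfying the equations in $U^c$.

If two elements of $E$ agree on $T$, then they agree on $U$. By closedness they then have the same residual $(M-\lambda)w-z$. So the residuals of elements of $E$ form an affine space of dimension at most $t$. Its members are supported on $U$, and it contains $0$ because $v\in E$.

Hence there is $T'\subseteq U$, with $|T'|\le t$, such that any residual vanishing on $T'$ is zero. For $R=U^c\cup T\cup T'$ we conclude that
$$\text{every }w\in W\text{ satisfying the equations in }R\text{ satisfies all the equations.}\tag6$$

*Step 3: listing candidates.* Fix $R$, in one of at most $2^n$ ways, and reveal all edges meeting $R$. This determines the linear operator
$$w|_{U^c\cup T}\longmapsto(Mw)|_{U^c\cup T}\qquad(w\in W).$$
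If $z=0$, then $\lambda$ is an eigenvalue of this operator. So the revealed edges leave at most $n+1$ possible data. For each, choose if possible one vector $w\in W\cap\mathcal C(U,a,b)$ satisfying the equations in $R$. These choices depend only on the revealed edges.

For the data of the witness a choice exists, since $v$ itself qualifies. By (6), the chosen vector satisfies all the equations. Lemma 11 now gives
$$\mathbb P\big(\mathcal B(U,a,b)\text{ occurs with a witness fitting the scheme}\big)\le2^n(n+1)e^{-Kn}q.$$

*Step 4: averaging.* Average this over a uniformly random scheme independent of $G$. By Lemma 10, the left side averages to at least $e^{-O(n)}q\,\mathbb P(\mathcal B(U,a,b))$. Cancel $q$ and take $K$ large. This proves (5). ∎

## 6. Sparse vectors

For a vertex set $S$, let $\operatorname{vol}(S)$ be the sum of its degrees. Let $\partial S$ be the set of vertices outside $S$ with exactly one neighbour in $S$. A graph on $[n]$ is *tame* (for $p$) if every $S$ with $1\le|S|\le\sigma$ satisfies:

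**(T1)** at least $\log n$ vertices outside $S$ have no neighbour in $S$;

**(T2)** $|\partial S|\ge\min(\log n,\ \operatorname{vol}(S)/325)$.

**Lemma 12.** *Fix $\varepsilon>0$. Whp, simultaneously for all $m$ with $(\frac12+\varepsilon)\log n/n\le m/N\le\frac12$, the graph $G_m$ is tame for $p=m/N$. Also, for any $p$ in this range, $G(n,p)$ is tame whp.*

*Proof.* In $G(n,p)$, a set $S$ of size $j\le\sigma$ has $(1-p)^j\ge(\log\log n)^{-2}$. So the number of vertices counted in (T1), and $|\partial S|$, are binomial with means at least
$$\frac n{2(\log\log n)^2}\qquad\text{and}\qquad\frac{jnp}{2(\log\log n)^2}.$$
The first mean, divided by $j\log(en/j)+\log n$, tends to infinity uniformly in $j\le\sigma$. The same is true of the second if $np\ge\log^2n$ or $j\ge n/\log^8n$.

Chernoff and a union bound therefore give (T1) for all $S$, and $|\partial S|\ge\log n$ in these two cases, with failure probability $n^{-\omega(1)}$. By transfer, the same holds for all the relevant $G_m$.

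It remains to prove (T2) when $np<\log^2n$ and $|S|<n/\log^8n$. Let $p^-=\frac{1+\varepsilon}2\log n/n$ and $p^+=2\log^2n/n$. In the standard monotone coupling, whp all graphs in question lie between $G^-=G(n,p^-)$ and $G^+=G(n,p^+)$. Call a vertex *light* if its degree in $G^-$ is at most $24$. Whp the following hold.

1. Every set of $j$ vertices, $1\le j\le4n/\log^8n$, spans fewer than $3j/2$ edges of $G^+$. Indeed, the expected number of exceptions is at most
$$\sum_j(en/j)^j(ejp^+/3)^{3j/2}=\sum_jO\big(\sqrt{j/n}\,\log^3n\big)^j=o(1).$$
2. No two light vertices are joined by a path of length at most $4$ in $G^+$. Indeed, the expected number of such paths is $O(n\log^8n)\cdot n^{-1-\varepsilon+o(1)}=o(1)$.

Consider any graph between $G^-$ and $G^+$. Deleting isolated vertices from $S$ changes neither side of (T2), so assume $S$ is nonempty and has none.

By property 1, fewer than $3|S|$ vertices outside $S$ have two or more neighbours in $S$. By property 1 again, these vertices together with $S$ span fewer than $6|S|$ edges. Hence
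$$\operatorname{vol}(S)\le|\partial S|+12|S|.$$

Let $h\le\operatorname{vol}(S)/25$ be the number of non-light vertices of $S$. Each light vertex of $S$ either has a neighbour in $\partial S$, or is within distance $2$ of another vertex of $S$. By property 2, that other vertex is not light, and different light vertices give different such neighbours or vertices. So $|S|\le|\partial S|+2h$. It follows that
$$\operatorname{vol}(S)\le13|\partial S|+\tfrac{24}{25}\operatorname{vol}(S),$$
which gives (T2). ∎

Let $J$ be the all-ones matrix. The complement of $G$ has adjacency matrix $-I-(A-J)$. We therefore treat $A$ and $A-J$ together.

**Lemma 13.** *Let $G$ be tame, and let $M=A-\theta J$ with $\theta\in\{0,1\}$. Suppose $w\ne0$ is sparse, with support $S$, and $(M-\lambda)w$ is supported on a set $Q$ with $|Q|<\log n$. Then $Mw=Aw$ and $\operatorname{vol}(S)\le325|Q|$.*

*In particular, every sparse eigenvector of $M$ is supported on isolated vertices and has eigenvalue $0$.*

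*Proof.* By (T1), some vertex outside $S\cup Q$ has no neighbour in $S$. Its row gives $\theta\sum_iw_i=0$, so $Mw=Aw$. The vector $(A-\lambda)w$ is nonzero at every vertex of $\partial S$, so $\partial S\subseteq Q$. Now apply (T2). For the last claim take $Q=\emptyset$. ∎

## 7. Proofs of Theorems 1 and 3

For a vertex $u$, let $M^u$ be $M$ with row and column $u$ deleted. Let $\xi$ be column $u$ of $M$ without its diagonal entry. It is a deterministic shift of a Bernoulli$(p)$ vector, and is independent of $M^u$.

For vectors indexed by $[n]\setminus\{u\}$ we keep the threshold $\sigma$. Since $\log\log\log n$ is increasing, Theorem 4 applies to $M^u$, with $c/2$ in place of $c$.

### 7.1 Repeated eigenvalues

We use the reduction of Tao and Vu [15]. For each eigenvalue of $M^u$ that has a spread eigenvector, choose one such vector, depending only on $G-u$. Fix $0<\gamma<\frac12$. Let $\mathcal O_u$ be the event that $\deg u\ge2\lceil\gamma\log n\rceil$ and $\xi$ is orthogonal to a chosen vector. There are fewer than $n$ chosen vectors, so Theorem 4 and Lemma 5(a) give
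$$\mathbb P(\mathcal O_u)=O(n^{-C})\quad\text{for every fixed }C.\tag7$$

**Proposition 14.** *For fixed $c,C>0$ and any $F$, with probability $1-O(n^{-C})$ every repeated eigenvalue of $M$ has a sparse eigenvector.*

*Proof.* Take $\gamma=\min(c,1)/20$. Assume (P1), and the conclusion of Lemma 8 with $\delta=\frac12$. Only $o(n)$ vertices have degree below $np/6$. Consequently,
$$\text{every spread eigenvector is nonzero at some vertex of degree at least }np/6.\tag8$$

Suppose $\lambda$ is repeated and all its eigenvectors are spread. Pick one, $v$, and a vertex $u$ as in (8). Since $v_u\ne0$, the vector $\xi$ lies in the range of $M^u-\lambda$. So $\xi$ is orthogonal to $\ker(M^u-\lambda)$.

Since $\lambda$ is repeated, some $\lambda$-eigenvector of $M$ vanishes at $u$. It restricts to a spread $\lambda$-eigenvector of $M^u$. Hence $\mathcal O_u$ occurs. Sum (7) over $u$. ∎

### 7.2 The kernel

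To cover every time in the process, we also need a strong probability bound for the eigenvalue $0$.

**Proposition 15.** *Let $\log n/(2n)\le p\le\frac12$ and $M=A-\theta J$, with $\theta\in\{0,1\}$. The probability that $G$ is tame and $\ker M$ contains a spread vector is $O(n^{-5})$.*

*Proof.* Put $k=\lceil10^{-5}\log n\rceil$. Outside an event of probability $e^{-\Omega(n)}$, statement (8) holds and all degrees are at most $3n/4$. A spread kernel vector is then nonzero at a vertex $u$ with $4k\le\deg u\le3n/4$. Writing $H$ for the Moore–Penrose inverse of $M^u$, the kernel equations give
$$\xi\in\operatorname{range}M^u,\qquad\xi^{\mathsf T}H\xi=-\theta.\tag9$$

Fix $u$. Working in $G-u$, let $\Lambda$ be the set of vertices adjacent to a vertex of degree at most $(\log n)/50$. Call $G-u$ *good* if $|\Lambda|\le n/\log n$ and the following hold for every $y$ that is a difference of two sums of $2k$ standard basis vectors.

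(i) Every spread $w$ with $M^uw=y$ has $\rho_k(w;[n]\setminus\{u\})\le n^{-14}$.

(ii) If some sparse $w$ satisfies $M^uw=y$, then $\operatorname{supp}y\subseteq\Lambda$.

Condition (i) fails with probability at most $n^{4k}O(e^{-n})$, by Theorem 4.

Condition (ii) holds whenever $G$ is tame. It is trivial if $w=0$. Otherwise, extend $w$ by zero at $u$ and apply Lemma 13 with $\lambda=0$ and $Q=\operatorname{supp}y\cup\{u\}$. Each vertex of $\operatorname{supp}y$ then has a neighbour in $\operatorname{supp}w$, and that neighbour has degree at most $325(4k+1)\le(\log n)/50$.

If $|\Lambda|>n/\log n$, then some $j=\lceil n/\log^2n\rceil$ vertices all have degree at most $(\log n)/50$. The expected number of edges meeting a given $j$-set is at least $j(\log n)/5$. So this has probability at most $(e\log^2n)^je^{-j(\log n)/40}$. Altogether,
$$\mathbb P(G\text{ is tame and }G-u\text{ is not good})=n^{-\omega(1)}.$$

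Now condition on a good $G-u$ and on $\deg u\in[4k,3n/4]$. List the neighbours of $u$ in random order, and condition on all but the last $4k$. The law of the last $4k$ has density at most $5^{4k}\le n$ with respect to independent uniform sampling from $[n]\setminus\{u\}$.

So (9) has conditional probability at most $n\pi$, where $\pi$ is its probability for $\xi=\xi_0+X+Y$. Here $\xi_0$ is fixed, and $X,Y$ are independent sums of $2k$ independent uniform basis vectors.

We decouple as in Costello, Tao and Vu [4]. Let $Y'$ be an independent copy of $Y$. By Cauchy–Schwarz, (9) holds for both $(X,Y)$ and $(X,Y')$ with probability at least $\pi^2$. In that case $y=Y-Y'$ lies in the range of $M^u$, so $w=Hy$ satisfies $M^uw=y$. Subtracting the two quadratic equations gives
$$(2\xi_0+2X+Y+Y')\cdot w=0.$$

Given $Y,Y'$ for which $M^uw=y$ and $w$ is spread, this equation has probability at most $n^{-14}$, by (i) and (2). If instead $w$ is sparse, then (ii) forces all $2k$ indices of $Y$ into $\Lambda\cup\operatorname{supp}Y'$. That has probability at most $(2/\log n)^{2k}=n^{-\omega(1)}$.

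Thus $\pi=O(n^{-7})$. Summing $n\pi$ over $u$ completes the proof. ∎

### 7.3 Proof of Theorem 1

Two isolated vertices make $0$ a repeated eigenvalue. If $u,u'$ are universal, then $e_u-e_{u'}$ is an eigenvector for $-1$, so three universal vertices make $-1$ repeated. This proves the "only if" direction for every graph.

Apply Proposition 14 with $C=5$, and Proposition 15, with $p=m/N$ and $F=-\theta J$. By transfer, their exceptional events have probability $O(n^{-3})$ in $G_m$. We may therefore take a union bound over $m$.

Together with Lemmas 12 and 13, this shows that whp the following holds for both values of $\theta$ and all $(\frac14+\varepsilon)n\log n\le m\le N/2$:

> All nonzero eigenvalues of $A(G_m)-\theta J$ are simple. Its kernel consists exactly of the vectors $v$ supported on isolated vertices with $\theta\sum_iv_i=0$.

The case $\theta=0$ is the second assertion of the theorem.

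For the first assertion take $\varepsilon=\frac1{12}$. Whp, $G_m$ has at least three isolated vertices for all $m\le\frac13n\log n$. So if $m\le N/2$ and $G_m$ has at most one isolated vertex, the displayed statement applies, and the spectrum is simple.

For $m>N/2$, note that the complements of $G_N,G_{N-1},\dots,G_0$ also form a random graph process. If $G_m$ has at most two universal vertices, its complement has at most two isolated vertices. The displayed statement then applies to the complement with $\theta=1$, and the kernel has dimension at most one. Hence $A(G_m)=-I-(A(\overline{G_m})-J)$ has simple spectrum. ∎

### 7.4 Proof of Theorem 3

By complementation, it suffices to treat $M=A-\theta J$ with $\theta\in\{0,1\}$ and $(1+\varepsilon)\log n/n\le p\le\frac12$. Whp $G$ is tame. By the binomial lower tail and a union bound, whp its minimum degree is at least $2\lceil\gamma\log n\rceil$, for a small constant $\gamma=\gamma(\varepsilon)>0$.

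On this event no $M^u$ has a sparse eigenvector. Otherwise Lemma 13 with $Q=\{u\}$ would give a nonempty set of volume at most $325$. By Proposition 14, applied to each $M^u$, whp all the matrices $M^u$ have simple spectrum.

Suppose an eigenvector $v$ of $M$ has $v_u=0$. Its restriction is an eigenvector of $M^u$ orthogonal to $\xi$. By simplicity, it is a multiple of one of the vectors chosen in Section 7.1. So $\mathcal O_u$ occurs. By (7), the probability that this happens for some $u$ is $o(1)$. ∎
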